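\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\sing}{sing}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\cur}[1]{[\![#1]\!]}
\numberwithin{equation}{section}

\title[Area-minimizers with prescribed singularities]{Area-minimizing submanifolds with prescribed isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a singular bridge principle that preserves area-minimization in every dimension and codimension, without assuming strict stability or strict minimality. This answers a question of N.~Smale. In particular, any finite list of regular area-minimizing cones, placed at any distinct points of Euclidean space, is the list of tangent cones of a connected area-minimizing submanifold with smooth boundary. The principle also applies to unstable and non-conical pieces. As an application, every finite subset of the ball in $\R^4$ is the singular set of an area-minimizing Lipschitz graph over that ball.
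\end{abstract}

\maketitle

\section{Introduction}

The bridge principle asserts that minimal submanifolds whose boundaries have been joined by thin strips can be perturbed to a single minimal submanifold. It goes back to L\'evy and Courant, and was proved for smooth nondegenerate submanifolds of any dimension and codimension by Smale (\cite{NS1}) and White (\cite{W1,W2}). Building on \cite{CHS}, Smale bridged strictly stable hypercones without disturbing their vertices, and obtained stable minimal hypersurfaces with many singular points (\cite{NS2}). He later treated cones of higher codimension using the Fredholm theory of conic operators (\cite{NS3}). Dimler proved that strictly stable cones of any dimension $n\geq3$ and any codimension can be bridged so that the result is strictly stable, and graphical when the data are (\cite{D}). This gave minimal graphs in $\R^7$ with any finite number of singularities.

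Smale asked whether such examples can be area-minimizing. He suggested that they should be when the cones are strictly minimizing hypercones whose union is uniquely area-minimizing (\cite{NS2}, Sec.~5; see \cite{D}, Sec.~7). White's method produces minimizers, but these may lose the singularities. Dimler and Gaia recently obtained minimizers from suitably positioned special Lagrangian cones by keeping the calibration, including Lipschitz graphs of dimension five, and they record the general question as unresolved (\cite{DG}). Near a single vertex, Hardt and Simon proved that minimization persists under perturbation for hypercones satisfying strictness hypotheses (\cite{HS}, Theorem 4.4; see also \cite{NS4,Ni}). Their main tool is a foliation that has no counterpart in higher codimension. Much more can be prescribed if one may change the ambient metric (\cite{L1,L2,S3,Z}).

In this paper we answer Smale's question for all regular area-minimizing cones, in any codimension and in the Euclidean metric (Theorems \ref{main} and \ref{cones}). The pieces need not be cones. They may be any compact minimal submanifolds that extend past their boundaries and whose singularities have regular multiplicity one tangent cones, with no assumption on the rate of convergence. Existence requires no stability, and each of stability and strict stability is inherited when present. Non-conical pieces and the removal of strict stability are both raised as problems in \cite{D}, Sec.~7, although in view of \cite{NS3} we do not claim the bare existence statement for exact cones as new. Another problem raised there is to find a Lipschitz minimal graph with several singularities over a convex domain, such as a ball. We obtain area-minimizing examples over the ball in $\R^4$ with any prescribed finite singular set (Theorem \ref{ball}). Four is the lowest possible dimension (\cite{FC}).

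There are three difficulties.
\begin{enumerate}
\item The stability operator need not be invertible, and the domain degenerates as the bridges become thin. We make the bridges minimal to infinite order along their center curves. The equation can then be solved on a fixed domain with no boundary condition, where the linearization is onto (Sec.~3 and 4).
\item A competing minimizer may smooth out a vertex at a very small scale $\lambda$, and without strict minimality there is no evident cost for doing so. We show by unique continuation at infinity that the competitor must then be displaced at unit scale by at least a fixed power of $\lambda$. A perturbation vanishing to high enough order at the vertex is negligible in comparison (Sec.~6.2).
\item No uniform boundary regularity is available for the competitor along the bridges. We use the maximum principle on its support instead (Sec.~6.3).
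\end{enumerate}
As in \cite{W1}, the normalized difference of the two surfaces converges to a Jacobi field. Here that field may blow up at the vertices, so stability does not force it to vanish. We exclude it by a comparison of areas (Sec.~6.4).

\section{Preliminaries}

\subsection{Notation and Function Spaces}
Fix $n\geq2$ and $m\geq1$. For an $n$-dimensional submanifold of $\R^{n+m}$ we write $A$, $H$, $\nabla$ and $\Delta$ for the second fundamental form, mean curvature, normal connection and Laplacian. Maps into $\R^{n+m}$ are differentiated componentwise, $du$ is the differential of $u$, and $\Jac F$ is the Jacobian of $F$. A compact oriented $M$ is \emph{(uniquely) area-minimizing} if $\cur{M}$ is a (the only) minimizer of the mass $\Mass$ among integral currents in $\R^{n+m}$ with boundary $\partial\cur M$. A cone is area-minimizing if its truncations are. We use freely the compactness and constancy theorems, the monotonicity formula and Allard's theorem (\cite{S2}).

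A \emph{regular minimal cone} $C$ is the cone over a closed embedded minimal submanifold $\Sigma^{n-1}$ of the unit sphere. We write $r$ for the distance to the vertex. A set $S\subset\R^{n+m}$ is \emph{conically singular} at a finite set $P\subset S$ if $S\setminus P$ is a smooth embedded $n$-manifold without boundary and, near each $p\in P$, $S-p$ is the graph of a normal section $w$ over a regular minimal cone $C_p$ with
\[
r^{k-1}|\nabla^kw|\to0\quad\text{as } r\to0,\text{ for each }k\geq0 .
\]
By \cite{S1}, a stationary integral varifold has this form wherever it has a regular tangent cone of multiplicity one.

Fix a smooth $\rho:S\setminus P\to(0,1]$ equal to $|x-p|$ near each $p$, and set
\[
[u]:=|du|+\rho^{-1}|u| .
\]
On a cone, or a graph over one, we use $r$ in place of $\rho$. Since $|A|\leq c\rho^{-1}$, the quantity $[u]$ is comparable to $|\nabla u|+\rho^{-1}|u|$ for normal $u$. A \emph{domain} is a compact $\Omega\subset S$ which is the closure of an open set containing $P$ and has smooth boundary. The space $H^k_\beta(\Omega)$ consists of the normal sections with
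\[
\|U\|_{k,\beta}^2:=\sum_{i\leq k}\int_\Omega\rho^{2i-2\beta-n}|\nabla^iU|^2<\infty .
\]
Smooth sections vanishing near $P$ are dense in it. Constants $c$ never depend on the parameter $\epsilon$ or on the index $j$ of a sequence.

\subsection{Stability}
The second variation form and the stability operator $L=\Delta+\tilde A$ are given by
\[
Q(V)=\int\big(|\nabla V|^2-|A\cdot V|^2\big)=\int\big(|dV|^2-2|A\cdot V|^2\big)=-\int V\cdot LV .
\]
We write $Q_Y$ for the first integral taken over $Y$. A minimal $M$ is \emph{stable} if $Q(V)\geq0$ for all normal $V$ compactly supported in $\Int M\setminus P$, and \emph{strictly stable} if $Q(V)\geq c^{-1}\int\rho^{-2}|V|^2$ for all such $V$.

On a cone, with $t=\log r$, we have $r^2L=\mathcal L:=\partial_t^2+(n-2)\partial_t+L_\Sigma$, where $L_\Sigma=\Delta_\Sigma+\tilde A_\Sigma$. Let $\mu_i$ be the eigenvalues of $-L_\Sigma$, and let $\gamma_i^\pm\in\mathbb C$ be the roots of $\gamma^2+(n-2)\gamma=\mu_i$. The real parts of these roots, for the cones under consideration, are called \emph{critical}. They form a discrete set. After expanding in eigensections and taking the Fourier transform in $t$, the operator $e^{-\beta t}\mathcal Le^{\beta t}$ becomes multiplication by
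\begin{equation}\label{symbol}
(\beta+\sqrt{-1}\,\xi-\gamma_i^+)(\beta+\sqrt{-1}\,\xi-\gamma_i^-).
\end{equation}

We will also use a standard consequence of elliptic regularity. Suppose $M$ is minimal with bounded geometry at scale $\rho$, and $u$ is a normal section whose graph is minimal and for which $[u]\leq\delta_0$, a small constant. Then at interior points
\begin{equation}\label{ell}
\rho^k|\nabla^ku|\leq c_k\sup|u|,\qquad |Lu|\leq c\,[u]\big(|\nabla^2u|+\rho^{-1}[u]\big),
\end{equation}
where the supremum is over a ball whose radius is a fixed small multiple of $\rho$.

\subsection{Approximate Solutions}
\begin{defn}
A \emph{bridge configuration} $(S,K,\Gamma)$ consists of a conically singular $S$, a domain $K$ near which $S$ is minimal, and a finite (possibly empty) disjoint union $\Gamma$ of smooth embedded arcs in $S$, each meeting $K$ exactly at its two endpoints and transversally to $\partial K$. It is an \emph{approximate solution} if $H$ vanishes to infinite order along $\Gamma$.
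\end{defn}

The components of $K$ are the pieces to be joined, and $\Gamma$ consists of the center curves of the bridges. Every bridge configuration becomes an approximate solution after an arbitrarily $C^1$-small change of $S$ that fixes $\Gamma$ and a neighborhood of $K$ (Lemma \ref{formal}).

Given an approximate solution, let $K^+$ be the union of $K$ and a thin closed collar near which $S$ is minimal, and set
\[
N_\epsilon:=\{x\in S:\dist(x,K\cup\Gamma)\leq\epsilon\}.
\]
There are no nonzero compactly supported stationary varifolds, so every component of $K^+\setminus P$ meets $\partial K^+$. Fix a domain $\Omega$ with $K^+\cup\Gamma\subset\Int\Omega$. For the same reason, after deleting small balls outside $K^+\cup\Gamma$ we may assume that every component of $\Omega\setminus P$ meets $\partial\Omega$.

\begin{defn}
A continuous map $F:\Omega\to\R^{n+m}$, smooth on $\Int\Omega\setminus P$, is \emph{$(\epsilon,\nu)$-admissible} if it is a minimal immersion on $(K^+\cup N_{3\epsilon})\setminus P$ and
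\begin{equation}\label{adm}
|F-\id|\leq\epsilon^2,\qquad|\nabla^k(F-\id)|\leq\epsilon^2\rho^{\nu-k}\quad(1\leq k\leq5).
\end{equation}
\end{defn}

Near $p\in P$ such a map is a translation up to an error $O(\rho^\nu)$. For $\nu\geq 2$ it therefore preserves the tangent cones.

\subsection{Main Results}
\begin{thm}\label{main}
Let $(S,K,\Gamma)$ be an approximate solution.
\begin{itemize}
\item[(a)] Let $\nu\geq2$. For all small $\epsilon$ there is an $(\epsilon,\nu)$-admissible map $F$ fixing $P$. More generally, one can prescribe $F(p)=p+a_p$ for any vectors with $|a_p|\leq\epsilon^3$.
\end{itemize}
Moreover, there are $\epsilon_0>0$ and $\nu_0\geq2$ with the following property. Let $F$ be $(\epsilon,\nu)$-admissible with $\epsilon<\epsilon_0$ and $\nu\geq2$, and let $D$ be any domain with $K\subset D\subset N_\epsilon$. Then $F$ is an embedding, and the minimal submanifold $M=F(D)$ satisfies:
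\begin{itemize}
\item[(b)] If $K^+$ is stable (strictly stable), then $M$ is stable (strictly stable).
\item[(c)] If $S$ is oriented, $K$ is uniquely area-minimizing, each component of $K^+$ is area-minimizing, and $\nu\geq\nu_0$, then $M$ is uniquely area-minimizing.
\item[(d)] If $\Omega$ is a Lipschitz graph over a subset of $\R^n$, then so is $M$.
\end{itemize}
\end{thm}

When $K$ is a disjoint union of truncated cones, the hypothesis on $K^+$ in (c) follows from the hypothesis on $K$ by scaling. Thus Smale's suggestion holds without strict minimality and in every codimension. The hypothesis on $K$ can in turn be arranged by truncating the cones near their vertices.

\begin{thm}\label{cones}
Let $C_1,\dots,C_N$ be $n$-dimensional regular minimal cones in $\R^{n+m}$, none of them a plane. Let $p_1,\dots,p_N$ be distinct points and let $\nu\geq2$. There is a compact embedded minimal submanifold $M$, with smooth boundary and connected regular part, whose singular set is $\{p_1,\dots,p_N\}$ and which near $p_i$ is a graph of size $O(r^\nu)$ over $p_i+C_i$. If all the $C_i$ are stable, strictly stable, or area-minimizing, then $M$ is respectively stable, strictly stable, or uniquely area-minimizing.
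\end{thm}

Tangent cones of minimizers are minimizing. Hence there is no constraint, beyond the obvious one, on the positions and types of finitely many regular conical singularities of a connected minimizer.

\begin{thm}\label{ball}
Let $B\subset\R^4$ be the open unit ball and let $Z\subset B$ be finite. There is a Lipschitz map $v:\overline B\to\R^4$ with area-minimizing graph which is smooth on $\overline B\setminus Z$ and whose graph has a tangent cone congruent to the Lawson--Osserman cone over each point of $Z$. Also, for every $N$ there are a solid ellipsoid $E\subset\R^4$ and a Lipschitz map $u:E\to\R^3$ with exactly $N$ singular points whose graph is area-minimizing and strictly stable.
\end{thm}

\section{Existence and Growth Estimates for the Stability Operator}

\subsection{Existence}
The next proposition combines the weighted theory of \cite{LM} with the classical duality between solvability and unique continuation (\cite{Ma}). By \emph{unique continuation} we mean Aronszajn's theorem (\cite{Ar}): a smooth section over a connected manifold which locally satisfies $|\Delta\phi|\leq c(|\phi|+|\nabla\phi|)$ and vanishes on an open set is zero.

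\begin{prop}\label{onto}
Let $\Omega$ be a domain such that each component of $\Omega\setminus P$ meets $\partial\Omega$. Let $L'$ be $\Delta$ plus smooth lower order terms, with $L'=L$ near $P$. If $\beta$ is not critical and $k\geq0$, then $L':H^{k+2}_\beta(\Omega)\to H^k_{\beta-2}(\Omega)$ has a bounded right inverse.
\end{prop}
\begin{proof}
By \eqref{symbol}, $\mathcal L:e^{\beta t}H^{k+2}(\R\times\Sigma)\to e^{\beta t}H^k(\R\times\Sigma)$ is an isomorphism. Near $p$, identify $S$ with $C_p$ by the graph map and identify the normal bundles by projection. The coefficients of $r^2L'-\mathcal L$ tend to zero with all derivatives as $t\to-\infty$. Hence $\mathcal L+\chi(r^2L'-\mathcal L)$ is still an isomorphism if $\chi$ is a cut-off to sufficiently negative $t$. This gives a bounded solution operator for $L'$ near $p$.

Away from $P$, the Dirichlet problem on small balls gives local solution operators, after extending the data across $\partial\Omega$. Patching these with a partition of unity yields a bounded $R$ such that $L'R-I$ is a sum of terms involving first order commutators supported away from $P$. Thus $L'R-I$ is compact, and $L'$ has closed range.

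Let $\phi$ be a functional annihilating the range. By restricting test sections to $\Omega$, it defines a distribution on $S\setminus P$ which is supported in $\Omega$ and satisfies $(L')^*\phi=0$ on all of $S\setminus P$. This distribution is smooth and vanishes outside $\Omega$, so it is zero by unique continuation. By density $\phi=0$. Hence $L'$ is a surjection of Hilbert spaces.
\end{proof}

\subsection{Growth Estimates}
Let $C$ be a regular minimal cone. The first lemma is a version of Simon's three-annulus lemma (\cite{S1}).

\begin{lem}\label{three}
For each non-critical $\beta$ there are $\Lambda>1$ and $\delta\in(0,\delta_0)$ with the following property. Let $M$ be the graph of a normal section $w$ over $C\cap\{a/4<r<4b\}$, and let $u$ be a normal section of $M$ on $\{a/2<r<2b\}$. Suppose $[w],[u]\leq\delta$ and that $M$ and the graph of $u$ are minimal. Then the maximum of $r^{-\beta}|u|$ over $\{a\leq r\leq b\}$ is attained at a point where $r\leq\Lambda a$ or $r\geq b/\Lambda$.
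\end{lem}
\begin{proof}
Otherwise take counterexamples with $\Lambda\to\infty$ and $\delta\to0$. Rescale so that the maximum occurs at $r=1$, and divide $u$ by the maximum. By \eqref{ell}, a subsequence converges to a nonzero solution of $LJ=0$ on $C\setminus\{0\}$ with $|J|\leq r^\beta$. Each Fourier coefficient of $J$ is a combination of $r^{\gamma_i^+}$ and $r^{\gamma_i^-}$, with a logarithm if the roots agree. Since $\beta$ is not critical, the bound on $(0,\infty)$ forces every coefficient to vanish, a contradiction.
\end{proof}

The second lemma is proved by a Carleman argument.

\begin{lem}\label{sucp}
Let $u$ be a normal section on $C\cap\{r>1\}$ with $[u]\leq\delta_0$ and minimal graph. If $u=O(r^{-k})$ as $r\to\infty$ for every $k$, then $u=0$ for large $r$.
\end{lem}
\begin{proof}
Work on the cylinder $\R\times\Sigma$, with $|u|_k=\sum_{i\leq k}|\nabla^iu|$ and $L^2$ norms computed in the product metric. By \eqref{ell}, all derivatives of $u$ decay faster than any exponential, and $|\mathcal Lu|\leq c|u|_1|u|_2$ for $t\geq1$.

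By Weyl's law there are $O(\tau_0^{n-1})$ critical numbers of size at most $3\tau_0$. So for each large $\tau_0$ there is a $\tau\in[\tau_0,2\tau_0]$ such that $-\tau$ has distance at least $c^{-1}\tau^{2-n}$ from the critical set. For rapidly decaying $v$, \eqref{symbol} gives $\|e^{\tau t}v\|\leq c\tau^{2n-4}\|e^{\tau t}\mathcal Lv\|$. The $L^2$ elliptic estimate and interpolation then give
\begin{equation}\label{carl}
\|e^{\tau t}|v|_2\|\leq c\big(\|e^{\tau t}\mathcal Lv\|+\tau^2\|e^{\tau t}v\|\big)\leq\tau^{2n}\|e^{\tau t}\mathcal Lv\| .
\end{equation}

Let $a(T)=\||u|_2\|_{L^2(t>T)}$, and suppose $a(T)>0$ for all $T$. The higher Sobolev norms of $u$ are bounded, so interpolation gives $|u|_1\leq c\,a(T)^{1/2}$ on $\{t>T\}$. For $T$ large take $\tau_0=a(T)^{-1/(8n)}$, $\tau$ as above, and $h=\tau^{-1/2}$. Let $\chi(t)$ increase from $0$ to $1$ on $[T,T+h]$, with $|\chi'|^2+|\chi''|\leq c\tau$. Then
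\[
|\mathcal L(\chi u)|\leq c\,a(T)^{1/2}|\chi u|_2+c\tau|u|_2\mathbf 1_{[T,T+h]} .
\]
Apply \eqref{carl} to $\chi u$. The first term on the right is absorbed, since $\tau^{2n}a(T)^{1/2}\leq c\,a(T)^{1/4}$. Thus, for all large $T$,
\[
a(T+2h)\leq c\tau^{2n+1}e^{-\sqrt\tau}a(T)\leq\tfrac12a(T),\qquad h\leq a(T)^{1/(16n)} .
\]
On iterating, the steps $h$ are summable. Hence $a$ vanishes at a finite $T$, a contradiction.
\end{proof}

\section{The Perturbation Problem}

Let $\Pi$ be the orthogonal projection onto the normal bundle of $S$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Increasing $\nu$, we may assume it is not critical. Let $k=n+4$. Put $V_a=\sum_p\zeta_pa_p$, where the $\zeta_p$ are cut-offs with disjoint supports and $\zeta_p=1$ near $p$. Let $H^\perp(a,U)$ be the image under $\Pi$ of the mean curvature vector of $\id+V_a+U$.

Near $P$, $\rho H^\perp$ is independent of $a$. It is a smooth function of $(U/\rho,\nabla U,\rho\nabla^2U)$ which vanishes at zero, with uniform bounds in charts rescaled by $\rho$. Since $H^k$ is an algebra in these charts and $\rho^{\nu-1}\leq1$, the map $H^\perp$ is $C^1$ from a neighborhood of zero in $(\R^{n+m})^P\times H^{k+2}_\nu(\Omega)$ to $H^k_{\nu-2}(\Omega)$. We have $H^\perp(0,0)=H$, and the derivative in $U$ at the origin satisfies the hypotheses of Proposition \ref{onto}. By the implicit function theorem, for all small $a$ and $f$ there is a solution of
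\[
H^\perp(a,U)=H-f,\qquad\|U\|_{k+2,\nu}\leq c\big(|a|+\|f\|_{k,\nu-2}\big).
\]

Take $f=\chi_\epsilon H$, where $\chi_\epsilon=1$ within distance $3\epsilon$ of $\Gamma$, $\chi_\epsilon=0$ beyond distance $4\epsilon$, and $|\nabla^i\chi_\epsilon|\leq c\epsilon^{-i}$. Since $H$ vanishes to infinite order on $\Gamma$, we have $\|f\|_{k,\nu-2}=O(\epsilon^l)$ for every $l$. Hence $\|U\|_{k+2,\nu}\leq c\epsilon^3$, and by the Sobolev inequality $F=\id+V_a+U$ satisfies \eqref{adm} for small $\epsilon$. It is smooth by elliptic regularity. Finally, $H-f=0$ on $K^+\cup N_{3\epsilon}$ and $\Pi$ is injective on the normal spaces of $F$, so $F$ is minimal there.
\end{proof}

Intrinsic and Euclidean distances are comparable for nearby points of $\Omega$, also near $P$. Thus \eqref{adm} implies that every admissible map with $\nu\geq2$ satisfies
\begin{equation}\label{lip}
|F(x)-F(y)-(x-y)|\leq c\epsilon^2|x-y|\qquad(x,y\in\Omega).
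\end{equation}
In particular, $F$ is an embedding for small $\epsilon$.

We next compare graphs over $F(\Omega)$ with graphs over $\Omega$. It is essential that the error in \eqref{area} is quadratic in $u$.

\begin{lem}\label{transfer}
Let $F$ be $(\epsilon,\nu)$-admissible, with $\epsilon$ small and $\nu\geq2$. Let $u$ be a normal field along $F$ and let $v=\Pi u$. Then
\begin{equation}\label{uv}
[u-v]+|u\cdot\nabla^2F-A\cdot v|\leq c\epsilon^2\rho^{\nu-1}[u].
\end{equation}
At points of $K^+$ where $[u]\leq\delta_0$, we also have
\begin{equation}\label{area}
\big|\big(\Jac(F+u)-\Jac F\big)-\big(\Jac(\id+v)-1\big)\big|\leq c\epsilon^2\rho^{\nu-1}[u]^2 .
\end{equation}
\end{lem}
\begin{proof}
In an orthonormal tangent frame of $S$, $u-v=-\sum_i\big(u\cdot d(F-\id)e_i\big)e_i$. Also $A\cdot v=u\cdot\nabla^2\id$. Now \eqref{uv} follows from \eqref{adm}.

Let $g_F$ be the metric induced by $F$, so that $|g_F-I|\leq c\epsilon^2\rho^{\nu-1}$. The metric induced by $F+u$ is $g_F-2B+du^Tdu$, where $B=u\cdot\nabla^2F$. Set
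\[
\Phi(g,B,\xi)=\sqrt{\det(g-2B+\xi^T\xi)}-\sqrt{\det g}\,(1-\tr_gB).
\]
Both $F$ and $\id$ are minimal on $K^+$. Hence the two differences in \eqref{area} are $\Phi(g_F,B,du)$ and $\Phi(I,A\cdot v,dv)$. For every $g$, the function $\Phi$ vanishes to second order at $(B,\xi)=0$. So \eqref{area} follows from \eqref{uv} and the mean value theorem.
\end{proof}

Expanding $\Phi$ also gives, for normal sections $v$ on $K^+$,
\begin{equation}\label{taylor}
\Jac(\id+v)=1+\tfrac12\big(|\nabla v|^2-|A\cdot v|^2\big)+O([v]^3).
\end{equation}

\section{Stability}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Set $\alpha=0$ in the strictly stable case and $\alpha=1$ in the stable case. Fix a domain $K'$ with $K\subset\Int K'$ and $K'\subset\Int K^+$. We claim that
\begin{equation}\label{hardy}
\int\rho^\alpha[V]^2\leq c\,Q(V)
\end{equation}
for normal sections $V$ of $S$ compactly supported in $\Int K'\setminus P$. For $\alpha=0$ this is immediate from $|A|\leq c\rho^{-1}$.

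For $\alpha=1$, put $I=\int\rho^{-1}|V|^2$ and $G=\int\rho|\nabla V|^2$. Choose a non-critical $\beta\in(\frac{2-n}2,\frac{3-n}2)$, so that $\|\rho^{-1}V\|_{0,\beta-2}^2\leq I$. Proposition \ref{onto} on $K^+$ gives $W$ with $LW=\rho^{-1}V$ and $\int[W]^2\leq c\|W\|_{2,\beta}^2\leq cI$. Let $\zeta$ be a cut-off supported in $\Int K^+$ and equal to $1$ on $K'$. By density, $Q$ is nonnegative on the span of $V$ and $\zeta W$. The Cauchy--Schwarz inequality for $Q$ gives
\[
I=-Q(V,\zeta W)\leq Q(V)^{1/2}Q(\zeta W)^{1/2}\leq c\,Q(V)^{1/2}I^{1/2},
\]
so $I\leq cQ(V)$. In the same way,
\[
G\leq Q(V,\rho V)+c(GI)^{1/2}+cI\leq c\,Q(V)^{1/2}(G+I)^{1/2}+c(GI)^{1/2}+cI .
\]
Hence $G\leq cQ(V)$, which proves the claim.

Now let $V$ be compactly supported in $\Int N_\epsilon\setminus P$. Choose fixed cut-offs with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ near $K$ and $\spt\chi_1\subset\Int K'$. Then
\begin{align*}
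Q(V)&=Q(\chi_1V)+Q(\chi_2V)-\int\big(|d\chi_1|^2+|d\chi_2|^2\big)|V|^2\\
&\geq c^{-1}\int\rho^\alpha[V]^2-c\int_{\spt\chi_2}|V|^2 .
\end{align*}
On $\spt\chi_2$, the section $V$ is supported in tubes of radius $O(\epsilon)$ about $\Gamma$. By the Poincar\'e inequality on their cross-sections, the last integral is at most $c\epsilon^2\int\rho^\alpha[V]^2$. So \eqref{hardy} holds for these $V$ as well when $\epsilon$ is small.

Finally, let $u$ be a test section on $M$ and let $V=\Pi u$. By \eqref{adm} and \eqref{uv}, the second variation of $M$ in the direction $u$ differs from $Q(V)$ by at most $c\epsilon^2\int\rho[V]^2$. For small $\epsilon$ it is therefore at least $c^{-1}\int\rho^\alpha[u]^2$.
\end{proof}

\section{Area-Minimization}

We begin with two known facts, whose short proofs we include.

\begin{lem}\label{unique}
Let $C$ be an oriented regular minimal cone. If a locally area-minimizing cycle $T$ equals $\cur C$ outside a ball, then $T=\cur C$.
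\end{lem}
\begin{proof}
By Almgren's theorem (\cite{Al}), $\sing T$ is a closed set of Hausdorff dimension at most $n-2$. It therefore disconnects no component of $C\setminus\{0\}$. By analytic continuation, $T=\cur C$ near every point of $C\setminus(\{0\}\cup\sing T)$. On a large ball $T$ has no more mass than $\cur C$, so $T$ has no other part.
\end{proof}

\begin{lem}\label{mp}
Let $T$ be area-minimizing and let $f$ be $C^2$. If $f|_{\spt T}$ has a local maximum at $y\notin\spt\partial T$, then $\tr_ED^2f(y)\leq0$ for some $n$-plane $E$.
\end{lem}
\begin{proof}
Suppose not. After subtracting a small multiple of $|\cdot-y|^2$, the maximum is strict and $\tr_ED^2f>0$ near $y$ for all $E$. For small $\tau>0$, the field $(f-f(y)+\tau)_+^2Df$ on $\spt T$ has compact support near $y$. Its tangential divergence is nonnegative, and is positive near $y$. This contradicts stationarity.
\end{proof}

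\subsection{The Competitors}
Suppose Theorem \ref{main}(c) fails for every choice of $\epsilon_0$ and $\nu_0$. Then there are $\epsilon_j\to0$, $\nu_j\to\infty$, $(\epsilon_j,\nu_j)$-admissible maps $F_j$, domains $K\subset D_j\subset N_{\epsilon_j}$, and area-minimizing currents $T_j$ with
\[
T_j\neq\cur{M_j},\qquad\partial T_j=\partial\cur{M_j},\qquad M_j:=F_j(D_j).
\]
Put $S_j=F_j(\Omega)$. We pass to subsequences freely and always take $j$ large.

We have $\Mass(T_j)\leq\Hn(M_j)\to\Hn(K)$, and the supports are bounded by the convex hull property. Apply the compactness theorem to the cycles $T_j-\cur{M_j}$. Since $K$ is uniquely area-minimizing, $T_j\to\cur K$ and the mass measures converge to that of $K$. By monotonicity,
\begin{equation}\label{haus}
\sup_{y\in\spt T_j}\dist(y,K\cup\Gamma)\to0 .
\end{equation}
By Allard's theorem, near any compact subset of $\Int K\setminus P$ the current $T_j$ is the oriented multiplicity one graph of a normal section $u_j$ of $S_j$, and $u_j\to0$ smoothly. We also regard $u_j$ as a field along $F_j$.

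\subsection{Estimates Near the Singularities}
Fix a non-critical $\beta\in(0,1)$, and let $\Lambda,\delta$ be given by Lemma \ref{three} for all the cones $C_p$. Fix $p\in P$, and write $p_j=F_j(p)$ and $r=|\cdot-p_j|$. Choose $r_0$ so small that $B_{8r_0}(p)$ meets $\Omega$ only in the conical part of $\Int K$ at $p$, and that $S_j\cap B_{4r_0}(p_j)$ is the graph over $p_j+C_p$ of a section with $[w]\leq\delta$.

Let $\lambda_j=\lambda_j(p)$ be the infimum of those $s>0$ for which $u_j$ extends smoothly to $S_j\cap\{s/8<r<2r_0\}$, with $[u_j]\leq\delta$, in such a way that $T_j$ agrees with its graph in $\{s/4<r<r_0\}$. Then $\lambda_j\to0$. On $\{\lambda_j/3<r<r_0\}$ the extension is unique and has minimal graph.

\begin{lem}\label{poly}
Along a subsequence, there are $\kappa,c>0$ and $r_*\in(0,r_0)$ such that, with $\eta_j:=\max_{r_*\leq r\leq r_0}|u_j|$,
\begin{equation}\label{polyb}
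\lambda_j^{1+\kappa}\leq c\eta_j\qquad\text{and}\qquad|u_j|\leq c\eta_jr^{-\kappa}\quad\text{for }\lambda_j<r\leq r_0 .
\end{equation}
\end{lem}
\begin{proof}
Let $\eta_j'$ be the maximum of $|u_j|$ over $\{r_0/(4\Lambda)\leq r\leq r_0\}$. Apply Lemma \ref{three} with $b=r_0/4$ and $a\downarrow\lambda_j$. Since $|u_j|\leq\delta r$, we obtain
\begin{equation}\label{vshape}
|u_j|\leq c\big(\eta_j'+\lambda_j^{1-\beta}\big)r^\beta\qquad(\lambda_j<r\leq r_0).
\end{equation}
If $\lambda_j^{1-\beta}\leq\eta_j'$ along a subsequence, we are done. So assume $\lambda_j^{1-\beta}>\eta_j'$. Then $\lambda_j>0$, and \eqref{vshape} and \eqref{ell} give
\begin{equation}\label{neck}
[u_j]\leq c(\lambda_j/r)^{1-\beta}\qquad(2\lambda_j\leq r\leq r_0/2).
\end{equation}

Translate $p_j$ to the origin and dilate by $\lambda_j^{-1}$. Then $S_j$ converges to $C_p$. By monotonicity and compactness, $T_j$ converges to a locally area-minimizing cycle $T_\infty$. The rescaled $u_j$ converge to a section $u_\infty$ over $C_p\cap\{r>1/3\}$ whose graph is $T_\infty$ outside $B_{1/2}$.

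Suppose $u_\infty$ vanished for large $r$. Then $T_\infty=\cur{C_p}$ by Lemma \ref{unique}. By Allard's theorem, $s=\lambda_j/2$ would be allowed in the definition of $\lambda_j$, which is absurd. So by Lemma \ref{sucp} there is a $\kappa>0$, with $-\kappa$ not critical, such that $r^\kappa|u_\infty|$ is unbounded as $r\to\infty$.

Let $\Lambda',\delta'$ be the constants of Lemma \ref{three} for the exponent $-\kappa$. By \eqref{neck}, we can fix $R$ large and $b$ small so that the lemma applies to $u_j$ on $\{R\lambda_j\leq r\leq b\}$ for all large $j$. At some point with $r>\Lambda'R$, the function $r^\kappa|u_\infty|$ strictly exceeds its maximum over $\{R\leq r\leq\Lambda'R\}$. Therefore
\[
\max_{R\lambda_j\leq r\leq b}r^\kappa|u_j|\geq c^{-1}\lambda_j^{1+\kappa},
\]
and this maximum is not attained in $\{r\leq\Lambda'R\lambda_j\}$. It is then attained where $r\geq r_*:=b/\Lambda'$, so it is at most $\eta_j$. This proves \eqref{polyb} except on $\{\lambda_j<r<R\lambda_j\}$, where $r^\kappa|u_j|\leq c\lambda_j^{1+\kappa}\leq c\eta_j$.
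\end{proof}

Increasing $\kappa$ and decreasing $r_*$, we use the same constants for all $p\in P$. Set
\[
X_j:=\spt T_j\setminus\bigcup_pB_{r_*/2}(p),\qquad d_j:=\dist(\cdot,S_j),\qquad h_j:=\max_{X_j}d_j .
\]
Then $\eta_j\leq h_j\to0$. If $h_j=0$, then \eqref{polyb} gives $\spt T_j\subset S_j$. As each component of $\Omega\setminus P$ meets $\partial\Omega$, the constancy theorem would then give $T_j=\cur{M_j}$. So $h_j>0$. By \eqref{polyb} and \eqref{ell}, along a subsequence
\[
u_j/h_j\to J\quad\text{in }C^2_{\mathrm{loc}}(\Int K\setminus P),\qquad LJ=0,\qquad|J|\leq1\text{ near }\partial K .
\]

\subsection{Estimates Along the Bridges}
By \eqref{haus}, $X_j$ lies in a uniform tubular neighborhood of the smooth part of $S_j$. Write the nearest point projection onto $S_j$ as $F_j\circ\pi_j$. We first check that $S_j$ is minimal at the feet of this projection.

\begin{lem}\label{confine}
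For large $j$, $\pi_j(X_j)\subset K^+\cup N_{3\epsilon_j}$.
\end{lem}
\begin{proof}
Suppose $y_j\in X_j$ violate this. By \eqref{haus} we may assume $y_j\to y\in\Gamma\setminus K$. Let $s=\dist(\cdot,\Gamma)$ and
\[
f=s^2-\tfrac1{2n}|\cdot-y_j|^2 .
\]
On $\Gamma$ near $y$ we have $\tr_ED^2s^2\geq2(n-1)$ for every $n$-plane $E$. Hence $\tr_ED^2f>0$ on a ball $\overline B_a(y_j)$ of fixed small radius, which stays away from $K$. By \eqref{haus}, $f<0$ on $\spt T_j\cap\partial B_a(y_j)$, while $f(y_j)\geq0$. By Lemma \ref{mp}, the maximum of $f$ over $\spt T_j\cap\overline B_a(y_j)$ is attained on $\partial M_j$, where $s\leq\epsilon_j+\epsilon_j^2$.

Thus $s(y_j)\leq\epsilon_j+\epsilon_j^2$, and so $d_j(y_j)\leq\epsilon_j+2\epsilon_j^2$. It follows that $s(\pi_j(y_j))\leq2\epsilon_j+4\epsilon_j^2<3\epsilon_j$, a contradiction.
\end{proof}

Let $y\in X_j$, and write $y=x+z$ with $x=F_j(\pi_j(y))$. Let $A_j$ be the second fundamental form of $S_j$ at $x$. The differential of $F_j\circ\pi_j$ at $y$ is the orthogonal projection onto $T_xS_j$ followed by $(I-A_j\cdot z)^{-1}$. Moreover, $\frac12D^2d_j^2$ is the identity minus this differential. By Lemma \ref{confine}, $\tr(A_j\cdot z)=0$. So for any $n$-plane $E$,
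\begin{align}
\Jac\big((F_j\circ\pi_j)|_E\big)&\leq\det(I-A_j\cdot z)^{-1}\leq1+cd_j^2,\label{jac}\\
\tr_ED^2d_j^2&\geq2\theta^2-c\theta d_j-cd_j^2\geq\theta^2-c_1d_j^2,\label{hess}
\end{align}
where $\theta$ is the Hilbert--Schmidt norm of the projection of $E$ to the normal space of $S_j$ at $x$, and $c_1>0$ is a fixed constant.

\begin{lem}\label{barrier}
Let $\omega$ be a smooth function with $\omega>0$ and $\Delta\omega+c_1\omega<0$ on a compact set $Y\subset\Omega\setminus P$. For large $j$, the function $d_j^2/(\omega\circ\pi_j)$ on $\spt T_j$ has no positive local maximum in $X_j\cap\pi_j^{-1}(Y)$.
\end{lem}
\begin{proof}
Suppose it has one at $y$, with value $\mu$. Then $y\notin\partial M_j$, since $d_j(y)>0$, and $f=d_j^2-\mu\,\omega\circ\pi_j$ has a local maximum at $y$. We have $\tr_ED^2(\omega\circ\pi_j)=\Delta\omega+O(\theta)+o(1)$, with constants depending on $\omega$. By \eqref{hess} and $d_j\to0$, for every $E$ we get
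\[
\tr_ED^2f\geq\theta^2-c\theta d_j^2-d_j^2\Big(c_1+\frac{\Delta\omega}\omega+o(1)\Big)\geq-d_j^2\Big(c_1+\frac{\Delta\omega}\omega+o(1)\Big)>0 .
\]
This contradicts Lemma \ref{mp}.
\end{proof}

For small $\sigma>0$, let $K_\sigma$ be the domain obtained from $K$ by removing the boundary collar of width $\sigma$. Set $O_j(\sigma)=\{y\in X_j:\pi_j(y)\notin K_\sigma\}$.

\begin{lem}\label{limit}
The field $J$ is not identically zero, and it tends to zero at every point of $\partial K\setminus\Gamma$.
\end{lem}
\begin{proof}
On a fixed smooth neighborhood of $\partial K\cup\Gamma$ in $\Omega\setminus P$, solve $\Delta\omega=-\varphi$ with boundary value $1$. Here $0\leq\varphi\leq3c_1$, and $\varphi=3c_1$ near $\partial K\cup\Gamma$. That set has measure zero, so we can take $\|\varphi\|_{L^n}$ so small that $1\leq\omega\leq2$. Then $\Delta\omega+c_1\omega<0$ near $\partial K\cup\Gamma$. For a fixed small $\sigma$, Lemma \ref{barrier} and \eqref{haus} give
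\[
\sup_{O_j(\sigma)}d_j^2\leq2\max_{\partial K_\sigma}|u_j|^2 .
\]
If $J\equiv0$, it follows that $d_j=o(h_j)$ uniformly on $X_j$, contrary to the definition of $h_j$.

Next let $q\in\partial K\setminus\Gamma$. The Hopf barrier of a small ball in $S$ touching $K$ from outside at $q$ gives a smooth function $\omega_0$ on a small closed ball $Y\subset S\setminus\Gamma$ about $q$ such that
\[
\omega_0(q)=0,\qquad\omega_0>0\text{ on }(K\cap Y)\setminus\{q\},\qquad\Delta\omega_0+c_1\omega_0<0 .
\]
Normalize it so that $\omega_0\geq2$ on $K\cap\partial Y$. For small $\tau>0$, $\omega_0+\tau$ is still a strict supersolution. By \eqref{haus}, for large $j$ it is at least $\tau/2$ on $\pi_j(X_j)\cap Y$ and at least $1$ on $\pi_j(X_j)\cap\partial Y$. Lemma \ref{barrier}, applied on $Y\cap\{\omega_0\geq-\tau/2\}$, gives $d_j^2\leq h_j^2(\omega_0+\tau)\circ\pi_j$ on $X_j\cap\pi_j^{-1}(Y)$. Hence $|J|^2\leq\omega_0$ on $Y\cap\Int K$.
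\end{proof}

\subsection{Comparison of Areas}
\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $T_j(\sigma)$ be the restriction of $T_j$ to the complement of $O_j(\sigma)$. Its boundary is the graph of $u_j$ over $\partial K_\sigma$. Define
\[
e_j(\sigma):=\Mass(T_j(\sigma))-\Hn(F_j(K_\sigma)).
\]
Below, $o(1)$ refers to $j\to\infty$ with the other parameters fixed.

\emph{Upper bound.} By the constancy theorem, $F_j\circ\pi_j$ pushes $T_j-T_j(\sigma)$ forward to $\cur{F_j(D_j\setminus K_\sigma)}$, since the two have the same boundary. By \eqref{jac},
\[
\Mass(T_j-T_j(\sigma))\geq(1-ch_j^2)\,\Hn(F_j(D_j\setminus K_\sigma)).
\]
Since $\Mass(T_j)\leq\Hn(M_j)$ and $\Hn(D_j\setminus K_\sigma)\leq c\sigma+o(1)$, we find
\begin{equation}\label{upper}
e_j(\sigma)\leq(c\sigma+o(1))h_j^2,
\end{equation}
with $c$ independent of $\sigma$. For $\sigma'<\sigma$, \eqref{area} and \eqref{taylor} give
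\begin{equation}\label{diff}
e_j(\sigma')-e_j(\sigma)=\tfrac12h_j^2\big(Q_{K_{\sigma'}\setminus K_\sigma}(J)+o(1)\big).
\end{equation}

\emph{Lower bound.} Fix $\sigma$ and let $Y$ be the closure of $K^+\setminus K_\sigma$. Let $W$ be any Lipschitz normal section on $Y$ with $W=J$ on $\partial K_\sigma$ and $W=0$ on $\partial K^+$. We claim that
\begin{equation}\label{lower}
e_j(\sigma)\geq-\tfrac12h_j^2\big(Q_Y(W)+o(1)\big).
\end{equation}
To prove this we turn $T_j(\sigma)$ into a competitor for $K^+$. Put $\nu=2\kappa+3$. Since $\nu_j\to\infty$ and $\rho\leq1$, the map $F_j$ is $(\epsilon_j,\nu)$-admissible for large $j$.

Let $U_{j,p}=\{x\in K:|x-p|<2\lambda_j(p)\}$ and $G_j=K_\sigma\setminus\bigcup_pU_{j,p}$. Then
\[
T_j(\sigma)=(F_j+u_j)_\#\cur{G_j}+\sum_pZ_{j,p},\qquad\partial Z_{j,p}=(F_j+u_j)_\#\partial\cur{U_{j,p}},
\]
where $Z_{j,p}$ is the remaining part of $T_j$ near $p_j$, and the masses add. If $\lambda_j(p)=0$, then $Z_{j,p}=0$. With $v_j=\Pi u_j$, make three changes:
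\begin{itemize}
\item replace the first term by $(\id+v_j)_\#\cur{G_j}$;
\item translate $Z_{j,p}$ by $p-p_j$;
\item add the affine homotopy between $F_j+u_j+p-p_j$ and $\id+v_j$ on $\partial U_{j,p}$.
\end{itemize}
The resulting current $T_j'$ has boundary $(\id+v_j)_\#\partial\cur{K_\sigma}$.

By \eqref{adm} and \eqref{uv}, the two maps in the homotopy have bounded differentials and differ by at most $c\lambda_j^\nu$. So the homotopy has mass at most $c\lambda_j^{n-1+\nu}$. The areas of $U_{j,p}$ and $F_j(U_{j,p})$ also differ by at most $c\lambda_j^{n-1+\nu}$. Using \eqref{area} on $G_j$, we get
\[
\Mass(T_j')-\Hn(K_\sigma)\leq e_j(\sigma)+c\epsilon_j^2\int_{G_j}\rho^{\nu-1}[u_j]^2+c\sum_p\lambda_j(p)^{n-1+\nu}.
\]
By \eqref{polyb} and \eqref{ell}, we have $[u_j]\leq ch_j\rho^{-\kappa-1}$ on $G_j$, and $\lambda_j^{2+2\kappa}\leq ch_j^2$. By the choice of $\nu$, both error terms are $o(h_j^2)$.

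Now add to $T_j'$ the graph over $Y$ of a normal section $W_j$ with $W_j=v_j$ on $\partial K_\sigma$, $W_j=0$ on $\partial K^+$, and $W_j/h_j\to W$ in the Lipschitz norm. By \eqref{taylor}, this graph has area $\Hn(Y)+\frac12h_j^2(Q_Y(W)+o(1))$. The sum has boundary $\partial\cur{K^+}$ and is supported in a small neighborhood of $K^+$. It thus splits into competitors for the components of $K^+$, so its mass is at least $\Hn(K^+)$. This proves \eqref{lower}.

\emph{Conclusion.} Combining \eqref{upper} at $\sigma'$ with \eqref{diff} and \eqref{lower} gives
\[
Q_{K_{\sigma'}\setminus K_\sigma}(J)\leq Q_Y(W)+c\sigma'\qquad(0<\sigma'<\sigma).
\]
Since $J$ is bounded near $\partial K$, letting $\sigma'\to0$ shows that $J\in H^1(K\setminus K_\sigma)$. Its trace on $\partial K$ is zero by Lemma \ref{limit}. So the extension $\overline J$ of $J$ by zero lies in $H^1(Y)$, and $Q_Y(\overline J)\leq Q_Y(W)$ for every $W$ as above. By density, $\overline J$ minimizes $Q_Y$ in $\overline J+H^1_0(Y)$.

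Consequently $L\overline J=0$ across $\partial K$, and $\overline J$ is a smooth Jacobi field on $\Int K^+\setminus P$. It vanishes on $K^+\setminus K$, which meets every component. By unique continuation $J\equiv0$, contradicting Lemma \ref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
Let $K_i=p_i+(C_i\cap\overline B_s)$ and $K=\bigcup K_i$, with $s$ small. Suppose first that the $C_i$ are area-minimizing, and let $T$ be a minimizer with boundary $\partial\cur K$. Since $\Mass(T)\leq cs^n$, monotonicity shows that $\spt T$ lies within distance $cs$ of the $p_i$. For small $s$, therefore, $T=\sum T_i$ with $T_i$ minimizing and $\partial T_i=\partial\cur{K_i}$. Replacing $K_i$ by $T_i$ in $p_i+C_i$ gives a locally minimizing cycle, so $T_i=\cur{K_i}$ by Lemma \ref{unique}. Thus $K$ is uniquely area-minimizing.

In all cases, join the components of $\partial K$ in a chain by disjoint arcs which leave the balls $\overline B_s(p_i)$ radially and otherwise avoid them. Form an approximate solution as in Sec.~9, oriented if the cones are. Now apply Theorem \ref{main} with exponent $\max\{\nu,\nu_0\}$, with $a_p=0$, and with $K\cup\Gamma\subset\Int D$.
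\end{proof}

\section{The Graphical Case}

Let $\pi$ be the projection onto $\R^n$. A set is a Lipschitz graph exactly when $|x-y|\leq c|\pi x-\pi y|$ on it. So Theorem \ref{main}(d) follows from \eqref{lip}, and the proof of Theorem \ref{main} is complete.

The Lawson--Osserman cone is the graph of $u_0(x)=\frac{\sqrt5}2|x|\,\eta(x/|x|)$, where $\eta:\mathbb S^3\to\mathbb S^2$ is the Hopf map (\cite{LO}). It is a regular cone in $\R^7$ which is area-minimizing (\cite{HL}) and strictly stable (\cite{DL}).

\begin{proof}[Proof of Theorem \ref{ball}]
Write $x=(x_1,x')\in\R\times\R^3$, with axes chosen so that the points $z=(z_1,z')$ of $Z$ have distinct first coordinates. On the segment $\ell=[-2,2]\times\{0\}$ mark the two endpoints and the points $(z_1,0)$. Let $S$ be the graph of a Lipschitz map $\R^4\to\R^3$ which equals $u_0(\cdot-q)$ near each marked point $q$ and is smooth elsewhere. Let $K$ consist of small truncations of these cones, and let $\Gamma$ be the part of $S\setminus\Int K$ over $\ell$. By the proof of Theorem \ref{cones}, $K$ is uniquely area-minimizing. By Lemma \ref{formal}, we may assume that $(S,K,\Gamma)$ is an approximate solution and is still a Lipschitz graph.

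Put $t=\epsilon^3$. Apply Theorem \ref{main} with $\nu=\nu_0$ and $N_{\epsilon/2}\subset D\subset N_\epsilon$, moving the vertex over $(z_1,0)$ by $(0,tz',0)$ and fixing the two end vertices. Then $M=F(D)$ is an area-minimizing, strictly stable graph of a Lipschitz map $u$.

The set $\pi(D)$ contains the $c^{-1}\epsilon$-neighborhood of $\ell$, and $|F-\id|\leq\epsilon^2$. By Brouwer's fixed point theorem, $\pi(M)$ contains the $(c^{-1}\epsilon-\epsilon^2)$-neighborhood of $\ell$. For small $\epsilon$, its interior therefore contains the ellipsoid
\[
E=\{(x_1,tx'):x\in\overline B\}.
\]
The singular points of $u|_E$ are exactly the points $(z_1,tz')$ with $z\in Z$. This proves the second assertion.

For the first, define $v:\overline B\to\R^3\times\R$ by
\[
v(x)=t^{-1}\big(u(x_1,tx'),\ \sqrt{1-t^2}\,x_1\big).
\]
The linear map $\iota(y_1,y',w)=(ty_1,y',w,\sqrt{1-t^2}\,y_1)$ is an isometric embedding of $\R^7$ in $\R^8$, and
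\[
(x,v(x))=t^{-1}\iota\big(x_1,tx',u(x_1,tx')\big).
\]
So the graph of $v$ is similar to the graph of $u|_E$. It is area-minimizing in $\R^8$, because orthogonal projection onto $\iota(\R^7)$ does not increase mass. Its singular points lie exactly over $Z$.
\end{proof}

\section{Remarks}

The case $\Gamma=\emptyset$ of Theorem \ref{main}(c) has a local consequence. For each regular area-minimizing cone $C$ there is a $\nu_0$ such that the graph of a normal section $w$ over $C$ is area-minimizing near the vertex whenever it is minimal and $[w]=O(r^{\nu_0-1})$. Indeed, by \eqref{ell} the maps $x\mapsto x+s^{-1}w(sx)$ are admissible for small $s$. This is a counterpart of \cite{HS}, Theorem 4.4, in any codimension, with fast decay in place of the strictness hypotheses. Our argument gives no explicit value for $\nu_0$.

As in \cite{NS2,D}, the boundary is allowed to move slightly, and this is what permits the singularities to survive. In those papers it is held fixed along the bridges. Here it moves there as well, by $O(\epsilon^l)$ for every $l$ when the vertices are fixed.

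Several questions from \cite{D} are not settled here. All of our examples have boundary, so we obtain no entire graph. We do not treat non-isolated singularities or tangent cones that are not regular, and we do not show that a given calibration is preserved. Finally, the passage from an ellipsoid to a ball in Theorem \ref{ball} uses one extra codimension, and we do not know whether this is necessary.

\section{Appendix: Constructing Approximate Solutions}

Suppose we are given disjoint pieces which extend minimally past their boundaries, and disjoint arcs which leave the pieces transversally to the boundary and within these extensions. Along each arc choose a field of $n$-planes which contains the tangent line and agrees near the ends with the tangent planes of the extensions. This can be done compatibly with given orientations, since the Grassmannian of oriented $(n-1)$-planes in $\R^{n+m-1}$ is connected. A thin strip tangent to this field, patched to the extensions by a cut-off, gives a bridge configuration. This is the construction of \cite{NS1} (see also \cite{D}, Sec.~8.1). Dimler corrects the strip so that $H=0$ along the arc. The formal part of the Cauchy--Kovalevskaya theorem does this to all orders.

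\begin{lem}\label{formal}
Let $(S,K,\Gamma)$ be a bridge configuration. There is a smooth normal section $w$ of arbitrarily small $C^1$ norm, compactly supported in $S\setminus K$ and with $w=0$ and $\nabla w=0$ on $\Gamma$, such that the mean curvature of its graph vanishes to infinite order along $\Gamma$.
\end{lem}
\begin{proof}
Near an arc, trivialize the normal bundle and choose coordinates $(y,s)\in\R^{n-1}\times\R$ on $S$ in which the arc lies in $\{s=0\}$. The projected mean curvature of the graph of $w$ has the form
\[
H^\perp(w)=a^{ik}(y,s,w,dw)\,\partial_i\partial_kw+b(y,s,w,dw),
\]
where $a^{ik}(y,s,0,0)=g^{ik}I$ and $b(y,s,0,0)=H$. Substitute the formal series $\sum_{l\geq2}w_l(y)s^l$. The coefficient of $s^{l-2}$ in $H^\perp(w)$ is $l(l-1)g^{nn}w_l$ plus an expression in $w_2,\dots,w_{l-1}$ and their derivatives. So there are unique smooth $w_l$ for which all coefficients vanish. They are all zero on a fixed neighborhood of the ends of the arc, since $S$ is minimal there.

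By Borel's lemma there is a smooth $w$ with this Taylor series which vanishes near the ends. Multiply it by a cut-off equal to $1$ within distance $\sigma$ of the arc and to $0$ beyond distance $2\sigma$. This does not change its jets along the arc. Since $w=O(s^2)$, the product has $C^1$ norm $O(\sigma)$. Finally, $\Pi$ is an isomorphism on the normal spaces of the graph, so the mean curvature vanishes to the same order as $H^\perp(w)$.
\end{proof}

\begin{thebibliography}{NS4}
\bibitem[Al]{Al} F. Almgren, \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.
\bibitem[Ar]{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957).
\bibitem[CHS]{CHS} L. Caffarelli, R. Hardt and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. \textbf{48} (1984).
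\bibitem[D]{D} B. Dimler, \emph{Minimal submanifolds with multiple isolated singularities}, arXiv:2409.20327.
\bibitem[DG]{DG} B. Dimler and F. Gaia, \emph{Special Lagrangians with multiple isolated singularities}, arXiv:2607.26302.
\bibitem[DL]{DL} B. Dimler and J. Lee, \emph{Strict stability of calibrated cones}, Proc. Amer. Math. Soc.
\bibitem[FC]{FC} D. Fischer-Colbrie, \emph{Some rigidity theorems for minimal submanifolds of the sphere}, Acta Math. \textbf{145} (1980).
\bibitem[HS]{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985).
\bibitem[HL]{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982).
\bibitem[LO]{LO} H. B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. \textbf{139} (1977).
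\bibitem[L1]{L1} Z. Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singularities}, arXiv:2110.13137.
\bibitem[L2]{L2} Z. Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.
\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{12} (1985).
\bibitem[Ma]{Ma} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier \textbf{6} (1956).
\bibitem[Ni]{Ni} G. Niu, \emph{Strict stability and strict minimality of regular area-minimizing hypercones: a quantitative characterization}, arXiv:2608.27398.
\bibitem[S1]{S1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983).
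\bibitem[S2]{S2} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.
\bibitem[S3]{S3} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. \textbf{197} (2023).
\bibitem[NS1]{NS1} N. Smale, \emph{A bridge principle for minimal and constant mean curvature submanifolds of $\R^N$}, Invent. Math. \textbf{90} (1987).
\bibitem[NS2]{NS2} N. Smale, \emph{Minimal hypersurfaces with many isolated singularities}, Ann. of Math. \textbf{130} (1989).
\bibitem[NS3]{NS3} N. Smale, \emph{Geometric P.D.E.s with isolated singularities}, J. Reine Angew. Math. \textbf{440} (1993).
\bibitem[NS4]{NS4} N. Smale, \emph{Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds}, Invent. Math. \textbf{135} (1999).
\bibitem[W1]{W1} B. White, \emph{The bridge principle for stable minimal surfaces}, Calc. Var. Partial Differential Equations \textbf{2} (1994).
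\bibitem[W2]{W2} B. White, \emph{The bridge principle for unstable and for singular minimal surfaces}, Comm. Anal. Geom. \textbf{2} (1994).
\bibitem[Z]{Z} Y. Zhang, \emph{On realization of tangent cones of homologically area-minimizing compact singular submanifolds}, arXiv:1502.03004.
\end{thebibliography}

\end{document}
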